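# Optimal Entropy Sketches for Turnstile Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

The *empirical entropy* of a nonzero vector $\mathbf x\in\mathbb Z^n$ is $H(\mathbf x)=\sum_v p_v\ln(1/p_v)$, where $p_v=|\mathbf x(v)|/\|\mathbf x\|_1$. Harvey, Nelson, and Onak showed in 2008 that $\epsilon^{-2}\operatorname{polylog}(n)$ bits suffice to estimate it under arbitrary insertions and deletions. The correct power of $\log n$ has remained open. We determine the space complexity up to a constant factor, for every $\epsilon$ between $n^{-1/6}$ and a small constant.

- Estimating $H(\mathbf x)$ to within a factor $1\pm\epsilon$ takes $\Theta(\epsilon^{-2}\log n)$ bits. This improves the upper bound by a factor of more than $\log^2 n$.
- Estimating $H(\mathbf x)$ to within an additive $\epsilon$ takes $\Theta(\epsilon^{-2}\log^3 n)$ bits. This improves the lower bound by a factor of $\log^2 n$.

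When all updates are positive, the same method gives a $(1\pm\epsilon)$-estimate in $O(\epsilon^{-2}+\log n)$ bits, improving the $O(\epsilon^{-2}\log^2 n)$ bound of Chakrabarti, Cormode, and McGregor. None of the algorithms uses a random oracle. They build on Pettie and Wang's idea of realizing a weight function as the Laplace exponent of a subordinator.

## 1 Introduction

A vector $\mathbf x\in\mathbb Z^n$ starts at zero and is modified by a sequence of operations

> $\mathsf{Update}(v,\Delta)$: add the integer $\Delta$ to $\mathbf x(v)$.

There are at most $n^c$ updates, each with $|\Delta|\le n^c$, for a fixed $c\ge2$. In a *turnstile* stream the signs of the updates and of the entries are arbitrary. For instance, $\mathbf x$ may be the difference of two histograms. In an *incremental* stream every $\Delta$ is positive. We set $H(\mathbf 0)=0$, so $0\le H(\mathbf x)\le\ln n$ always.

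**Definition 1 (Entropy estimators).** A one-pass algorithm with output $\hat H$ is an *$\epsilon$-multiplicative estimator* if, on every stream, $|\hat H-H(\mathbf x)|\le\epsilon H(\mathbf x)$ with probability at least $2/3$. It is an *$\epsilon$-additive estimator* if the error bound is $\epsilon$ instead.

Space is the worst-case number of bits kept between updates, including all stored random seeds. We place no restriction on the computation within an update or query. We assume throughout that $n$ exceeds a sufficiently large constant.

### 1.1 Prior Work

**Entropy in Turnstile Streams.** Bhuvanagiri and Ganguly [BG06] gave an early entropy sketch that supports deletions. Harvey, Nelson, and Onak [HNO08] obtained both kinds of estimator in $\epsilon^{-2}\operatorname{polylog}(n)$ bits. They interpolate between several moments $F_p$ with $p$ near 1, each estimated to relative accuracy finer than $\epsilon/\log n$. With the optimal moment sketches of Kane, Nelson, and Woodruff [KNW10a], this costs $\epsilon^{-2}\log^3 n$ bits, times factors polynomial in $\log\epsilon^{-1}$ and $\log\log n$.

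The known lower bound for additive estimation is $\Omega(\epsilon^{-2}\log n)$, up to a $\log\epsilon^{-1}$ factor [KNW10a]. If $\mathbf x$ is promised to be non-negative, skewed stable projections give an additive estimator in $O(\epsilon^{-2}\log n)$ bits using a random oracle [LZ11, CC13]. Recent work has studied other aspects of the problem, such as adversarial robustness [GLWYZ26] and quantum space [FXLGL26].

**Entropy in Incremental Streams.** Chakrabarti, Cormode, and McGregor [CCM10] gave a multiplicative estimator using $O(\epsilon^{-2}\log^2 n)$ bits and proved a lower bound of $\Omega(\epsilon^{-2}/\log^2\epsilon^{-1})$. Jayaram and Woodruff [JW19] gave an additive estimator using $O(\epsilon^{-2}(\log\log n+\log\epsilon^{-1}))$ bits and a random oracle. The latter yields a multiplicative guarantee only when $H(\mathbf x)$ is bounded away from zero.

**Lévy Processes in Sketching.** Cohen [Coh17] estimated $\sum_vG(\mathbf x(v))$ in incremental streams for weight functions of the form $G(z)=\int(1-e^{-rz})\,\nu(dr)$. Pettie and Wang [PW24] identified these functions with the Laplace exponents of *subordinators*, the non-negative Lévy processes. Their key lemma uses a subordinator to turn an exponential variable of rate $\lambda$ into one of rate $G(\lambda)$. In a sequel [PW25] they estimate the moment of any fixed Lévy exponent in turnstile streams, using $O(\epsilon^{-2}\log^2n)$ bits and a random oracle. Entropy is not the moment of a fixed function, since it is normalized by the unknown $\|\mathbf x\|_1$.

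### 1.2 New Results

The first two theorems settle the turnstile problem.

**Theorem 1 (Turnstile upper bound).** *For every $\epsilon\in(0,1)$ there is a linear sketch of $O(\epsilon^{-2}\log n)$ bits that is an $\epsilon$-multiplicative estimator for turnstile streams. Running it with accuracy $\epsilon/\ln n$ gives an $\epsilon$-additive estimator of $O(\epsilon^{-2}\log^3n)$ bits.*

**Theorem 2 (Turnstile lower bound).** *In turnstile streams, even with a random oracle:*

- *an $\epsilon$-multiplicative estimator needs $\Omega(\epsilon^{-2}\log n)$ bits if $n^{-1/5}\le\epsilon\le1/200$;*
- *an $\epsilon$-additive estimator needs $\Omega(\epsilon^{-2}\log^3n)$ bits if $n^{-1/6}\le\epsilon\le1$.*

Thus allowing negative entries makes additive estimation harder by a factor of $\log^2n$ in the random oracle model.

**Theorem 3 (Incremental streams).** *For every $\epsilon\in(0,1)$ there is an $\epsilon$-multiplicative estimator for incremental streams that uses $O(\epsilon^{-2}+\log n)$ bits.*

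We do not claim that Theorem 3 is tight. Its first term exceeds the lower bound of [CCM10] by a factor of $\log^2\epsilon^{-1}$.

Our starting point is the identity behind the samplers of [PW24]. If $(S_t)$ is a subordinator with Laplace exponent $G$ and $Y\sim\mathrm{Exp}(\lambda)$, then
$$\mathbb P(S_t<Y)=\mathbb E e^{-\lambda S_t}=e^{-tG(\lambda)}.$$
We use it in two modified ways.

First, the samplers search over the time $t$. We fix $t=1$ and search over a *scale* $\theta$, chosen at query time. This gives access to
$$\Psi_G(\theta)=\sum_{v\in[n]}G(\theta|\mathbf x(v)|).$$
For $G_*(z)=z\ln(1+1/z)$, the value of $\Psi_{G_*}$ at *any one* scale determines the entropy, given $\|\mathbf x\|_1$ and a correction term that is cheap to estimate. The sketch is therefore free to choose the scale at which it is most accurate.

Second, in turnstile streams a standard Cauchy variable $C$ takes the place of the exponential, since $\mathbb E\cos(\lambda S_1C)=\mathbb Ee^{-|\lambda|S_1}$ has the same value. Subordinating a stable variable is classical, and was used in sketching by Ganguly, Bansal, and Dube [GBD12].

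---

**Algorithm 1: $G$-Gauge (idealized)**

**Specifications:** There are $k$ rows. Row $j$ hashes each $v$ to a copy $S_{j,v}$ of $S_1$ and to a standard Cauchy variable $C_{j,v}$. It stores $W_j$, initially $0$, in the turnstile version, or $Z_j$, initially $\infty$, in the incremental version.

$\mathsf{Update}(v,\Delta)$: for each $j\in[k]$,

- turnstile: $W_j\gets W_j+\Delta S_{j,v}C_{j,v}$;
- incremental: draw a fresh $Y\sim\mathrm{Exp}(1)$ and set $Z_j\gets\min\{Z_j,\,Y/(\Delta S_{j,v})\}$.

$\mathsf{Query}$:

1. Let $I_j(\theta)$ be $1-\cos(\theta W_j)$ or $\mathbb 1[Z_j\le\theta]$, respectively, and let $A(\theta)=\frac1k\sum_jI_j(\theta)$.
2. Find the smallest $\theta\in\{2^{-1},2^{-2},\ldots\}$ with $A(\theta)\ge1/5$. If there is none, report $\mathbf x=\mathbf 0$.
3. Return $\theta$ and $\hat\Psi=-\ln(1-A(\theta))$.

---

Call a Laplace exponent $G$ *admissible* if $G(1)>1/2$ and $G(z/2)\le\frac45G(z)$ for all $z\in(0,1]$. An *$(\epsilon,\delta)$-gauge* for $G$ is a sketch that always reports $\mathbf x=\mathbf 0$ when this is so. Otherwise, with probability at least $1-\delta$, it returns $(\theta,\hat\Psi)$ such that
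$$1/6\le\Psi_G(\theta)\le1/2\qquad\text{and}\qquad|\hat\Psi-\Psi_G(\theta)|\le\epsilon.$$
Both upper bounds rest on the following lemma.

**Lemma 1 (Gauges).** *Fix an admissible $G$, and let $n^{-2}\le\epsilon,\delta\le1/50$. There are $(\epsilon,\delta)$-gauges for $G$ with the following costs.*

- ***Turnstile.*** *$O(\epsilon^{-2}\delta^{-1})$ linear counters of $O(\log n)$ bits each, and a seed of $O(\epsilon^{-1}\log n)$ bits.*
- ***Incremental.*** *$O(\epsilon^{-2}\delta^{-1}+\log\log n)$ bits, and a seed of $O(\epsilon^{-2}+\log n)$ bits.*

*A seed drawn for accuracy $\epsilon$ may be shared by any number of gauges with accuracy parameter at least $\epsilon$, and each of them keeps its own guarantee.*

The cosine statistic is due to [KNW10a]. The incremental registers are a scale-indexed variant of those in [Coh17, PW25].

### 1.3 Organization

Section 2 introduces the subordinator for entropy and two elementary tools. Section 3 proves Lemma 1, and Section 4 derives Theorems 1 and 3 from it. Section 5 proves Theorem 2. Section 6 concludes with an open problem.

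## 2 Subordinators and the Entropy Exponent

We need the following case of the Lévy–Khintchine theorem [Sat99]. Let
$$G(z)=\gamma z+\int_0^\infty(1-e^{-rz})\,\nu(dr),$$
where $\gamma\ge0$ and $\nu$ is a non-negative measure with $\int\min\{r,1\}\,\nu(dr)<\infty$. Then there is a process $(S_t)_{t\ge0}$ with independent, stationary, non-negative increments such that $\mathbb Ee^{-zS_t}=e^{-tG(z)}$ for all $t,z\ge0$. We call such a $G$ a *Laplace exponent*. It is non-decreasing and concave with $G(0)=0$, and hence subadditive.

The function $G(z)=z$, for which $S_t=t$, is admissible. We need one other example.

**Lemma 2 (The entropy exponent).** *The function $G_*(z)=z\ln(1+1/z)$ is an admissible Laplace exponent. Let $\rho(z)=|z|\ln(1+|z|)$. For $\mathbf x\ne\mathbf 0$ and $\theta>0$, writing $u=\theta\|\mathbf x\|_1$,*
$$\Psi_{G_*}(\theta)=u\,(H(\mathbf x)-\ln u)+\sum_v\rho(\theta\mathbf x(v)).\tag{1}$$

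*Proof.* Let $E\sim\mathrm{Exp}(1)$ and $U\sim\mathrm{Uniform}(0,1)$ be independent. Then
$$\mathbb E\big(1-e^{-zE/U}\big)=\int_0^1\frac{z}{z+s}\,ds=G_*(z).$$
So $G_*$ is the exponent of the unit-rate compound Poisson process with jumps distributed as $E/U$.

We have $G_*(1)=\ln2>1/2$. With $w=1/z\ge1$, the other admissibility condition reads $\ln(1+2w)\le\frac85\ln(1+w)$. It holds at $w=1$ because $3^5\le2^8$, and the right side has the larger derivative for $w\ge1/3$.

Finally, (1) follows by summing $G_*(z)=z\ln(1/z)+\rho(z)$ over the values $z=up_v$. ∎

The next two lemmas let us replace ideal random variables by short seeds. Put $\eta=n^{-6}$.

**Lemma 3 (Rounding).** *Let $X\ge0$ satisfy $\mathbb P(X>M)\le\eta$ for some $M=\operatorname{poly}(n)$. There is a variable $X'\in\eta\mathbb Z\cap[0,M]$ that is a function of $O(\log n)$ uniform bits and is stochastically dominated by $X$, such that $|\mathbb E\phi(X')-\mathbb E\phi(X)|\le4\eta$ for every 1-Lipschitz $\phi:\mathbb R_+\to[-1,1]$.*

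*Proof.* Truncating $X$ at $M$ changes $\mathbb E\phi$ by at most $2\eta$. Rounding down to a multiple of $\eta$ changes it by at most $\eta$. Now round every tail probability down to a multiple of $1/N$, where $N$ is the least power of two exceeding $M/\eta$. This moves the distribution by at most $M/N\le\eta$ in Wasserstein distance. ∎

**Lemma 4 (Products).** *If $u_1,\dots,u_n\in[0,2]$ are $r$-wise independent and $\sum_v\mathbb Eu_v\le\Lambda$, then*
$$\Big|\mathbb E\prod_v(1-u_v)-\prod_v(1-\mathbb Eu_v)\Big|\le2\Lambda^r/r!.$$

*Proof.* Let $e_j$ be the $j$th elementary symmetric polynomial. By induction on $r$,
$$\prod_v(1-u_v)=\sum_{j<r}(-1)^je_j(u)+(-1)^r\sum_{v_1<\dots<v_r}u_{v_1}\cdots u_{v_r}\prod_{v>v_r}(1-u_v).$$
The last term has absolute value at most $e_r(u)$. Apply this expansion to $u$ and to $\mathbb Eu$. The claim follows because $\mathbb Ee_j(u)=e_j(\mathbb Eu)$ for $j\le r$, and $e_r(\mathbb Eu)\le\Lambda^r/r!$. ∎

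## 3 Proof of Lemma 1

If $\mathbf x=\mathbf 0$, every $I_j$ vanishes and the gauge answers correctly. Assume $\mathbf x\neq\mathbf 0$ and write $\Psi=\Psi_G$.

Let $\theta_1=2^{-t_1}$ be the largest power of two with $\Psi(\theta_1)\le1/2$, and let $\theta_0=2^{-25}\theta_1$. Since $G(1)>1/2$, we have $\theta_1|\mathbf x(v)|<1$ for all $v$, and in particular $t_1\ge1$. Subadditivity and admissibility give
$$\Psi(\theta_1)>\tfrac14,\qquad\Psi(2^{-i}\theta_1)\le\tfrac12\left(\tfrac45\right)^i\quad(i\ge0).\tag{2}$$
In particular $\Psi(\theta_0)<0.002$. Admissibility also gives $G(2^{-i})\le(4/5)^iG(1)$, so $t_1=O(\log n)$.

### 3.1 Decoding

In each model we will build a single row, from a short seed, that has two properties.

- **(a)** $|\mathbb EI(\theta)-(1-e^{-\Psi(\theta)})|\le\epsilon/4$ for all $\theta\le\theta_1$.
- **(b)** $\mathbb E\sup_{\theta\le\theta_0}I(\theta)\le1/20$.

We use $k=O(\epsilon^{-2}\delta^{-1})$ rows with pairwise independent seeds. Specifically, view a seed as an element of a finite field of size greater than $k$, and give row $j$ the seed $\alpha+j\beta$ for uniformly random $\alpha,\beta$. Only $\alpha$ and $\beta$ are stored. They are never modified, and (a) only gets weaker as $\epsilon$ grows, so they can be shared as the lemma claims.

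Each $I_j$ takes values in $[0,2]$. By Chebyshev's inequality and a union bound, the following hold with probability at least $1-\delta/2$:

- $A(\theta)\le1/10$ for all $\theta\le\theta_0$;
- $|A(\theta)-(1-e^{-\Psi(\theta)})|\le\epsilon/2$ for each of the 25 powers of two in $(\theta_0,\theta_1]$.

Then $A(\theta_1)\ge1-e^{-1/4}-0.01>1/5$, so the selected scale $\theta$ lies in $(\theta_0,\theta_1]$. It satisfies
$$1/2\ge\Psi(\theta)\ge1-e^{-\Psi(\theta)}\ge0.19>1/6.$$
Both $1-A(\theta)$ and $e^{-\Psi(\theta)}$ exceed $1/2$, so their logarithms differ by at most $\epsilon$, as required.

### 3.2 Turnstile Rows

Let $\xi=S_1C$, with independent factors. Then
$$\mathbb E\cos(z\xi)=\mathbb Ee^{-|z|S_1}=e^{-G(|z|)}.$$
For all real $y$ we have $\min\{1,y^2\}\le7\int_0^1(1-\cos sy)\,ds$. Therefore
$$\mathbb E\min\{1,z^2\xi^2\}\le7G(z)\qquad(z\ge0).\tag{3}$$
In particular $\mathbb P(|\xi|>M)\le7G(1/M)$, so Lemma 3 applies to $|\xi|$. Call the rounded variable $\xi'$.

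Let $d=O(1/\epsilon)$ be sufficiently large. The row stores
$$W=\sum_v\sigma_v\xi'_v\,\mathbf x(v).$$
Here the $\sigma_v$ are $4d$-wise independent uniform signs, the $\xi'_v$ are $4d$-wise independent copies of $\xi'$, and the two families are independent. The seed has $O(d\log n)$ bits, and $W$ fits in $O(\log n)$ bits.

Fix $\theta\le\theta_1$. Put $a_v=\theta|\mathbf x(v)|\xi'_v$ and $Q=\sum_v\min\{1,a_v^2\}$. Absorbing the signs of $\mathbf x$ into $\sigma$, we have $\theta W=\sum_v\sigma_va_v$. By (3) and Lemma 3,
$$\mathbb EQ\le7\Psi(\theta)+8n\eta\le4.$$

*Property (b).* Condition on $(a_v)$. If some $a_v>1$ then $Q\ge1$, and otherwise $\mathbb E_\sigma(\theta W)^2=Q$. Hence $\mathbb E\min\{1,\theta^2W^2\}\le\mathbb EQ$. Moreover $\sup_{\theta\le\theta_0}I(\theta)\le2\min\{1,\theta_0^2W^2\}$. The expectation in (b) is thus at most $14\Psi(\theta_0)+16n\eta\le1/20$.

*Property (a).* Sharper bounds of this type appear in [KNW10a, GKM15]. A crude one is enough here.

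Condition on values $(a_v)$ with $Q\le d/2$. At most $d/2$ indices have $a_v>1$, and their signs are jointly uniform. Conditioned on those signs as well, the remaining signs are uniform and $2d$-wise independent.

Let $X=\sum_{v:a_v\le1}\sigma_va_v$. The first $2d$ moments of $X$ are the same as under fully independent signs. In particular $\mathbb EX^{2d}\le(2d-1)!!\,Q^d$. The Taylor polynomial of $e^{iX}$ of degree $2d-1$ has expected error at most
$$\frac{\mathbb EX^{2d}}{(2d)!}\le\frac{(Q/2)^d}{d!}\le(e/4)^d,$$
both for our signs and for fully independent ones. It follows that $\mathbb E_\sigma\cos(\theta W)$ is within $2(e/4)^d$ of $\prod_v\cos a_v$. Since $\mathbb P(Q>d/2)\le8/d$,
$$\Big|\mathbb E\cos(\theta W)-\mathbb E\prod_v\cos a_v\Big|\le2(e/4)^d+16/d.$$

By Lemma 3, $\mathbb E\cos a_v$ is within $4\eta$ of $e^{-G(\theta|\mathbf x(v)|)}$. Apply Lemma 4 with $u_v=1-\cos a_v$, $r=4d$, and $\Lambda=1$. It shows that $\mathbb E\prod_v\cos a_v$ is within $2/(4d)!+4n\eta$ of $e^{-\Psi(\theta)}$. The total error is at most $\epsilon/4$, which proves (a).

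### 3.3 Incremental Rows

Let $K=O(1/\epsilon)$ be sufficiently large. We split the unit time interval of the subordinator into $K$ blocks. Since $\mathbb P(S_{1/K}>M)\le2\,\mathbb E(1-e^{-S_{1/K}/M})\le2G(1/M)$, Lemma 3 applies to $S_{1/K}$. Call the rounded variable $S'$.

For each block $b\in[K]$, a seed $w_b$ of $O(\log n)$ bits generates pairwise independent copies $(S'_{v,b})_{v\in[n]}$ of $S'$. The seeds $w_1,\dots,w_K$ form a random walk, from a uniform start, on an expander whose nontrivial eigenvalues have absolute value at most $K^{-2}$. Such graphs exist with degree $\operatorname{poly}(K)$, by powering [GG81]. The walk is described by $O(\log n+K\log K)$ bits.

The row uses $\sum_bS'_{v,b}$ as its copy of $S_1$ for coordinate $v$. Given the seeds, $Z$ is a minimum of independent exponential variables. Hence
$$\mathbb P(Z>\theta)=\mathbb E\prod_bf_b(w_b),\qquad f_b=\prod_v(1-u_{v,b}),\qquad u_{v,b}=1-e^{-\theta\mathbf x(v)S'_{v,b}}.$$
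Stochastic domination gives $\mathbb Eu_{v,b}\le G(\theta\mathbf x(v))/K$. Therefore
$$\mathbb P(Z\le\theta)\le\sum_{v,b}\mathbb Eu_{v,b}\le\Psi(\theta),\tag{4}$$
which proves (b).

For (a), let $\theta\le\theta_1$. Lemma 4 with $r=2$, together with Lemma 3, shows that $\mathbb Ef_b$ is within $K^{-2}+4n\eta$ of $e^{-\Psi(\theta)/K}$.

Next write $\mathbb E\prod_bf_b(w_b)=\langle\mathbf 1,D_KP\cdots D_2PD_1\mathbf 1\rangle$, where $P$ is the walk operator and $D_b$ is multiplication by $f_b$. All these operators have norm at most 1. Replacing one copy of $P$ by the averaging operator therefore changes the value by at most $K^{-2}$, and replacing all of them gives $\prod_b\mathbb Ef_b$. Altogether,
$$|\mathbb P(Z>\theta)-e^{-\Psi(\theta)}|\le2/K+4nK\eta\le\epsilon/4.$$

It remains to store the rows compactly. We use a common offset, as in [KNW10b]. Let $\ell_j=\lfloor\log_2(1/Z_j)\rfloor$, so that $Z_j\le2^{-t}$ exactly when $\ell_j\ge t$. We keep an integer $o$, initially 0, and the numbers $(\ell_j-o)_+$ in unary. While their sum exceeds $5k$, we increment $o$. We abort if $o$ exceeds a suitable $O(\log n)$ bound on $t_1$. This takes $O(k+\log\log n)$ bits and determines $I_j(2^{-t})$ for all $t>o$. The query searches only these scales.

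Let $L_j=(\ell_j-t_1+1)_+$ at the end of the stream. By (2) and (4), $\mathbb P(L_j>i)\le\frac12(4/5)^i$. Thus $\mathbb EL_j\le5/2$ and $\mathbb EL_j^2=O(1)$. By Chebyshev's inequality, $\sum_jL_j\le5k$ with probability $1-O(1/k)\ge1-\delta/2$.

Each $\ell_j$ only increases over time, so on this event $o$ never passes $t_1-1$. Every scale needed in Section 3.1 is then available. This completes the proof of Lemma 1. ∎

## 4 Proofs of Theorems 1 and 3

We may assume $\epsilon\ge1/n$, since otherwise both theorems allow enough space to store $\mathbf x$. We first obtain error $\epsilon(1+H)$, and then deal with vectors of very low entropy. Write $F=\|\mathbf x\|_1$ and $H=H(\mathbf x)$.

### 4.1 From Gauges to Entropy

**Lemma 5 (Coarse estimator).** *Let $\epsilon\le1/4$ and $\delta\le1/50$, with $\epsilon,\delta=\Omega(1/n)$. From two gauges with parameters $(\Theta(\epsilon),\delta/4)$ and $O(\epsilon^{-1}\delta^{-1})$ further counters, one can compute $(\hat F,\hat H)$ such that, with probability at least $1-\delta$,*
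$$|\hat F-F|\le\epsilon F\qquad\text{and}\qquad|\hat H-H|\le\epsilon(1+H).$$
*The further counters use one pairwise independent hash function. In turnstile streams they are linear and have $O(\log n)$ bits each. In incremental streams they have $O(\log\log n+\log(\epsilon\delta)^{-1})$ bits each.*

*Proof.* We prove the bounds with $O(\epsilon)$ in place of $\epsilon$, for small $\epsilon$, which suffices after rescaling. If the gauges report $\mathbf x=\mathbf 0$, return $(0,0)$.

A gauge for $G(z)=z$ estimates $\theta F\ge1/6$ to within $\epsilon$. This gives $\hat F=(1\pm6\epsilon)F$.

A gauge for $G_*$ returns $(\theta,\hat\Psi)$. Let $u=\theta F$, $\Psi=\Psi_{G_*}(\theta)$, and $R=\sum_v\rho(\theta\mathbf x(v))$. By subadditivity $G_*(u)\le\Psi\le1/2$, so $u\le1$. Also $0\le R\le u^2$ and $u\ln(1/u)\le\sqrt u$. Identity (1) now gives $1/6\le uH+2\sqrt u$. Hence $uH\ge1/12$ or $u\ge1/576$, and in either case
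$$1/u\le576(1+H).\tag{5}$$

To estimate $R$, hash the coordinates pairwise independently into $B$ buckets, where $B$ is the least power of two exceeding $4/(\epsilon\delta)$. Maintain the sum $y_b$ of the entries in each bucket.

The function $\rho$ is twice continuously differentiable, with $\rho(0)=0$ and $|\rho''|\le2$. So $|\rho(s+t)-\rho(s)-\rho(t)|\le2|s||t|$. Adding the coordinates of each bucket one at a time, we get, for every $\theta$,
$$\Big|\sum_b\rho(\theta y_b)-R\Big|\le2\theta^2\sum_{v<v'\text{ in the same bucket}}|\mathbf x(v)||\mathbf x(v')|.$$
The last sum has expectation at most $F^2/(2B)$. With probability at least $1-\delta/4$, the right side is therefore at most $\epsilon u^2\le\epsilon$.

In incremental streams we replace each $y_b$ by a Morris counter [Mor78, NY22]. Such a counter approximates a count of size $\operatorname{poly}(n)$ to within a factor $1\pm\epsilon$, with failure probability $\delta'$, in $O(\log\log n+\log\epsilon^{-1}+\log(1/\delta'))$ bits. Take $\delta'=\delta/(4B)$. Since $|\rho'(z)|\le2|z|$, the additional error is $O(\epsilon)\sum_b(\theta y_b)^2=O(\epsilon)$.

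In both models we obtain $\hat R=R\pm O(\epsilon)$. With $\hat u=\theta\hat F$, return
$$\hat H=\frac{\hat\Psi-\hat R}{\hat u}+\ln\hat u.$$
By (1), the same formula without hats equals $H$, and $0\le\Psi-R\le1/2$. Thus $|\hat H-H|=O(\epsilon/u)$, which is $O(\epsilon(1+H))$ by (5). ∎

### 4.2 Removing a Dominant Coordinate

When $H$ is tiny, one coordinate carries almost all the mass and must be treated separately, as in [CCM10, HNO08]. We isolate it using a tree of coarse estimators, without learning its index. The accuracy falls geometrically with depth, so the whole tree costs about as much as its root.

It suffices to achieve relative error $O(\epsilon)$ for $\epsilon\le1/100$. Let $L=\lceil\log_2(1/\epsilon)\rceil$, and let $h:[n]\to\{0,1\}^L$ be pairwise independent, and independent of all other randomness. For each binary string $w$ of length $\ell\le L$, run Lemma 5 on the coordinates $v$ for which $h(v)$ begins with $w$, with parameters
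$$\epsilon_\ell=\epsilon\,(3/2)^\ell\le1/4,\qquad\delta_\ell=(19/20)^\ell/400.$$
All nodes share their gauge seeds. They also share one bucket hash function, of which each node uses as many output bits as it needs.

**Space.** The total number of gauge rows is
$$O\Big(\sum_\ell2^\ell\epsilon_\ell^{-2}\delta_\ell^{-1}\Big)=O\Big(\epsilon^{-2}\sum_\ell(160/171)^\ell\Big)=O(\epsilon^{-2}).$$
The total number of buckets is
$$O\Big(\sum_\ell2^\ell\epsilon_\ell^{-1}\delta_\ell^{-1}\Big)=O\big(\epsilon^{-1}(80/57)^L\big)=O(\epsilon^{-3/2}),$$
because $80/57<\sqrt2$. There are $O(1/\epsilon)$ nodes.

In turnstile streams this is a linear sketch of $O(\epsilon^{-2}\log n)$ bits. In incremental streams the space is
$$O\big(\epsilon^{-2}+\log n+\epsilon^{-3/2}(\log\log n+\log\epsilon^{-1})\big)=O(\epsilon^{-2}+\log n),$$
using $\epsilon^{-3/2}y\le\epsilon^{-2}+y^4$ for $y\ge0$.

**Query and correctness.** Fix a coordinate $v_*$ of largest magnitude, and condition on $h$. Consider the root, the nodes on the path to $h(v_*)$, and their siblings. All of these succeed with probability at least $1-2\sum_\ell\delta_\ell\ge0.9$. Assume that they do, and let $(\hat F,\hat H)$ be the output of the root.

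If $\hat H\ge1/20$, return $\hat H$. In this case $H\ge1/26$, so the error is at most $27\epsilon H$.

Otherwise $H\le1/10$. If $\hat F=0$, return 0. If not, then $p_{v_*}\ge e^{-H}\ge0.9$. Descend from the root, always moving to the child with the larger estimated norm. Every estimate consulted has relative error at most $1/4$, so the descent follows $h(v_*)$.

Let $V_\ell$ be the set of coordinates in the child *not* taken at depth $\ell$. Let $V_\infty$ be the set of coordinates other than $v_*$ in the final leaf. These sets partition $[n]\setminus\{v_*\}$. Define
$$\mu_\ell=\sum_{v\in V_\ell}p_v,\qquad\Gamma_\ell=\sum_{v\in V_\ell}p_v\ln(e/p_v),$$
and let $\mu$ and $\Gamma$ be their sums over $\ell\in\{1,\dots,L,\infty\}$. Then
$$H=\Gamma+\kappa(\mu),\qquad\text{where }\kappa(\mu)=-\mu-(1-\mu)\ln(1-\mu).\tag{6}$$
Each $v\ne v_*$ has $p_v\le0.1$, so $\Gamma\le2H$. Also $\mu_\ell\le\Gamma_\ell$.

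For $\ell\le L$, let $H_\ell$ be the entropy of $\mathbf x$ restricted to $V_\ell$. Then
$$\Gamma_\ell=\mu_\ell\big(1+H_\ell+\ln(1/\mu_\ell)\big).$$
The node for $V_\ell$ supplies $(\hat F_\ell,\hat H_\ell)$. Set $\hat\mu_\ell=\hat F_\ell/\hat F$, and substitute $\hat\mu_\ell$ and $\hat H_\ell$ in this formula to get $\hat\Gamma_\ell$. (Set $\hat\Gamma_\ell=0$ if $\hat F_\ell=0$.) The factor $\mu_\ell$ has relative error $O(\epsilon_\ell)$, and the bracket has absolute error $O(\epsilon_\ell)(1+H_\ell)$. Hence both $\hat\Gamma_\ell$ and $\hat\mu_\ell$ have absolute error $O(\epsilon_\ell\Gamma_\ell)$.

Let $\hat\Gamma=\sum_{\ell\le L}\hat\Gamma_\ell$ and $\hat\mu=\sum_{\ell\le L}\hat\mu_\ell$, and return $\hat\Gamma+\kappa(\hat\mu)$. Both $\mu$ and $\hat\mu$ lie in $[0,1/2]$, where $|\kappa'|\le\ln2$. By (6), the error is
$$O\Big(\Gamma_\infty+\sum_{\ell=1}^L\epsilon_\ell\Gamma_\ell\Big).$$

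By pairwise independence, a coordinate $v\ne v_*$ lies in $V_\ell$ with probability $2^{-\ell}$, and in $V_\infty$ with probability $2^{-L}\le\epsilon$. The expression in parentheses therefore has expectation, over $h$, at most
$$\epsilon\Gamma\Big(1+\sum_{\ell\ge1}(3/4)^\ell\Big)=4\epsilon\Gamma\le8\epsilon H.$$
By Markov's inequality it is $O(\epsilon H)$ with probability at least $0.99$. The overall success probability is at least $0.89$. This proves Theorems 1 and 3. ∎

## 5 Proof of Theorem 2

We prove the following claim.

> *If $n^{-1/5}\le\gamma\le1/200$, then estimating $H(\mathbf x)$ to within an additive $\gamma\ln n$ requires $\Omega(\gamma^{-2}\log n)$ bits.*

Since $H\le\ln n$, the multiplicative bound follows with $\gamma=\epsilon$. The additive bound follows with $\gamma=\epsilon/\ln n$.

In *Augmented Indexing*, Alice holds a string of $m$ bits. Bob holds an index and all the bits after that index, and must recover the indexed bit from a single message sent by Alice. Any fixed success probability above $1/2$ requires $\Omega(m)$ bits, even with public randomness [MNSW98, BJKK04].

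We use the majority encoding of Jayram, Kumar, and Sivakumar [JKS08], with geometrically weighted blocks as in [KNW10a]. The additional ingredient is a large set of tiny entries inserted by Bob. It turns a relative change of $\beta$ in the mass of the other entries into a change of $\Omega(\beta\ln n)$ in entropy.

**Encoding.** Let $k$ be the largest odd integer with $160\gamma\sqrt k<1$, so that $k=\Theta(\gamma^{-2})$. Put
$$\beta=2^{-k}\binom{k-1}{(k-1)/2}\ge\frac1{4\sqrt k}>40\gamma,$$
$$d=\lceil100/\beta^2\rceil,\qquad T=\lfloor\log_2n\rfloor,\qquad N=\lfloor\sqrt n\rfloor.$$
We use coordinates $(t,j,\sigma)\in[T]\times[d]\times\{\pm1\}$, and $dN$ auxiliary coordinates. Since $d=O(n^{2/5})$, there are at most $n$ coordinates in all.

Alice splits her $kT$ bits into blocks $a^1,\dots,a^T\in\{\pm1\}^k$. The players publicly draw independent uniform vectors $r^1,\dots,r^d\in\{\pm1\}^k$. For every $t$ and $j$, Alice adds $N2^t$ to coordinate $(t,j,\operatorname{sign}\langle a^t,r^j\rangle)$. She then sends the state of the estimator to Bob.

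Bob wants $a^t_i$ and knows all blocks after the $t$th. He continues the stream in three steps.

1. He cancels Alice's updates for the blocks after the $t$th.
2. For each $j$, he subtracts $N2^t$ from coordinate $(t,j,r^j_i)$.
3. He adds $2^t$ to each auxiliary coordinate.

The stream has $O(n)$ updates, each of magnitude at most $n^{3/2}$.

**The resulting entropy.** Let $D$ be the number of indices $j$ with $\operatorname{sign}\langle a^t,r^j\rangle\ne r^j_i$, and let $s=2D/d\in[0,2]$. In units of $dN2^t$, the nonzero entries of the final vector are as follows.

| Part | Magnitude of each entry | Total mass |
|---|---|---|
| auxiliary | $1/(dN)$ | $1$ |
| block $t$ | $1/d$ | $s$ |
| block $t'<t$ | $2^{t'-t}/d$ | $2^{t'-t}$ |

Put $b=1+\sum_{t'<t}2^{t'-t}\in[1,2)$ and $b'=\sum_{t'<t}(t-t')2^{t'-t}\ln2\ge0$. The entropy of the final vector is
$$f(s)=\ln(b+s)+\ln d+\frac{\ln N+b'}{b+s}.$$
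Bob knows the function $f$. On $[0,2]$ it satisfies
$$f'(s)\le1-\frac{\ln N}{16}\le-\frac{\ln n}{40}.\tag{7}$$

**Decoding.** The sum $\langle a^t,r^j\rangle$ without its $i$th term is zero with probability $2\beta$. In that case $\operatorname{sign}\langle a^t,r^j\rangle=a^t_ir^j_i$. Otherwise the sign is independent of $r^j_i$. So each $j$ contributes to $D$ independently with probability $1/2-\beta a^t_i$. This gives $\mathbb Es=1-2\beta a^t_i$ and $\operatorname{Var}s\le1/d$.

By Chebyshev's inequality, $a^t_i(1-s)\ge\beta$ with probability at least $0.99$. On this event, (7) gives
$$a^t_i\big(f(s)-f(1)\big)\ge\frac{\beta\ln n}{40}>\gamma\ln n.$$
Bob outputs the sign of $\hat H-f(1)$, and is correct with probability at least $2/3-0.01$. Alice's message must therefore have $\Omega(kT)=\Omega(\gamma^{-2}\log n)$ bits. A random oracle is just more public randomness, so the bound holds in that model too. ∎

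## 6 Conclusion

In turnstile streams, a $(1\pm\epsilon)$-estimate of entropy costs $\Theta(\epsilon^{-2}\log n)$ bits, the same as a $(1\pm\epsilon)$-estimate of $\|\mathbf x\|_1$. The best way to obtain an additive estimate, up to a constant factor, is to run the multiplicative estimator at accuracy $\epsilon/\ln n$. The upper bound comes from a single compound Poisson process, observed at a fixed time and at a scale chosen after the stream ends.

For incremental streams, a factor of $\log^2\epsilon^{-1}$ remains between the first term of Theorem 3 and the lower bound of [CCM10]. Our algorithm does not exploit the fact that $\|\mathbf x\|_1$ can be maintained exactly in such streams. We expect that the lower bound is the correct one.

**Conjecture 1.** *Incremental streams admit an $\epsilon$-multiplicative entropy estimator that uses $O(\epsilon^{-2}/\log^2\epsilon^{-1}+\log n)$ bits, for every $\epsilon\le1/2$.*
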